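\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\conjA}{\mathsf{A}}
\newcommand{\conjB}{\mathsf{B}}
\newcommand{\conjD}{\mathsf{D}}
\newcommand{\Hdg}{\mathsf{Hdg}}

\newtheorem{headthm}{Theorem}
\renewcommand{\theheadthm}{\Alph{headthm}}
\newtheorem{headcor}[headthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
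\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Convexity of the Hodge--Riemann locus]{Convexity of the Hodge--Riemann locus and the Hodge standard conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hodge--Riemann relations, hard Lefschetz theorem, Lorentzian polynomials, higher Hessians, standard conjectures, wonderful varieties}
\subjclass[2020]{14C25, 14C30, 14G17, 13E10, 52A20}

\begin{abstract}
We study how far the Hodge--Riemann relations propagate from a single class.
For any graded module with Poincar\'e duality, we prove that each connected component of the set of classes satisfying these relations is a convex cone, on which the initial products of the Lefschetz determinants are Lorentzian polynomials.
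With the same construction, we show that Grothendieck's standard conjectures do not depend on the polarization: if the algebraic classes on a smooth projective variety, in any characteristic, satisfy the hard Lefschetz theorem and the Hodge--Riemann relations for one ample class, then they do so for every real ample class.
In particular, the Hodge standard conjecture holds for all polarizations of the wonderful variety of a hyperplane arrangement.
\end{abstract}

\maketitle

\section{Introduction}

Let $H=H^0\oplus\cdots\oplus H^n$ be a graded real vector space with a Poincar\'e pairing, and let $V$ be a vector space acting on $H$ by commuting self-adjoint operators of degree one.
A class $\omega\in V$ is called \emph{Lefschetz} if the form $Q^i_\omega(x,y)=\langle\omega^{n-2i}x,y\rangle$ on $H^i$ is nondegenerate for all $i\le n/2$.
It is called \emph{Hodge--Riemann} if, in addition, $(-1)^iQ^i_\omega$ is positive definite on the kernel of $\omega^{n-2i+1}$.
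Such classes exist for compact K\"ahler manifolds, simple polytopes \cite{McM93}, Soergel bimodules \cite{EW14}, and matroids \cite{AHK18}; for the general theory, see \cite{LL97,AHL25}.

Each of these theories comes with a convex cone of Hodge--Riemann classes, and convexity is the hypothesis under which the mixed Hodge--Riemann relations are proved \cite{Cat08}.
We consider the situation in which only one Hodge--Riemann class is given, and ask which other classes are forced to be Hodge--Riemann.
Our first result says that a convex cone is always present.
We call the set of Hodge--Riemann classes the \emph{Hodge--Riemann locus} of $H$.

\begin{headthm}[Theorem~\ref{thm_convex}]\label{headA}
Every connected component $\cK$ of the Hodge--Riemann locus is an open convex cone.
The mixed hard Lefschetz theorem and the mixed Hodge--Riemann relations hold for arbitrary classes in $\cK$.
\end{headthm}

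Thus a Hodge--Riemann class lies in a unique maximal convex cone of such classes.
This is an analogue of G\aa rding's theorem on hyperbolicity cones \cite{Gar59}.
The closest earlier results concern the Hessian of a single form.
Convex components of the positive index cone of a cubic form appear in Wilson's work on Calabi--Yau threefolds \cite{Wil22}, and Cort\'es, Nardmann, and Suhr \cite{CNS16} treat forms of any degree on cones along whose entire boundary the form vanishes.
For a projective variety, $\cK$ can be strictly larger than the ample cone (see Example~\ref{ex_blowup}).

The boundary of $\cK$ is cut out by the \emph{Lefschetz determinants} $D_i(\omega)=\det Q^i_\omega$.
For a standard graded Artinian Gorenstein algebra these are, up to constants, the higher Hessians of the Macaulay dual generator \cite{MW09}.
For a projective variety $D_0$ is the volume polynomial, which is Lorentzian by a theorem of Br\"and\'en and Huh \cite{BH20}.
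The other $D_i$ need not even be log-concave (see Example~\ref{ex_flag}), but their initial products behave like volume polynomials.

\begin{headthm}[Theorem~\ref{thm_lorentzian}]\label{headB}
For every $k\le n/2$, the polynomial $D_0D_1\cdots D_k$ is, up to sign, Lorentzian on $\cK$.
\end{headthm}

Our second theme is the same question for algebraic cycles.
Let $X$ be a smooth projective variety over an algebraically closed field and $L$ be an ample class.
Grothendieck's standard conjectures \cite{Gro69,Kle68} predict that the ring $A^\bullet(X)$ of algebraic classes in $\ell$-adic cohomology satisfies the hard Lefschetz theorem and the Hodge--Riemann relations with respect to $L$.
We denote these two statements by $\conjA(X,L)$ and $\Hdg(X,L)$; the latter is the \emph{Hodge standard conjecture}.
As usual, $\conjB(X)$ is the algebraicity of the inverse Lefschetz operators, and $\conjD(X)$ says that $A^\bullet(X)$ equals the ring $N^\bullet(X)$ of cycles modulo numerical equivalence.

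It has long been known that $\conjB(X)$ does not depend on the polarization \cite{Kle68}.
For the Hodge standard conjecture in positive characteristic, the corresponding problem has, to our knowledge, been solved only in special cases.
One such case is dimension four, where the conjecture comes down to the signature of a form that does not involve $L$ (see \cite{Anc21}).
The natural argument is to join two polarizations by a segment and to show that the signature of $Q^i_\omega$ is constant along it, as in \cite{McM93}.
However, Deligne's hard Lefschetz theorem \cite{Del80} applies only to the rational points of the segment, so the signature could jump at an irrational one (see Example~\ref{ex_wall}).
We prove that it does not.

\begin{headthm}[Theorem~\ref{thm_real_HL}, Theorem~\ref{thm_independent}]\label{headC}
Let $X$ be a smooth connected projective variety over an algebraically closed field of any characteristic.
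\begin{enumerate}[\rm (i)]
\item If $\conjA(X,L)$ and $\Hdg(X,L)$ hold for one ample class $L$, then they hold for every ample class.
Moreover, $A^\bullet(X)_\RR$ then satisfies the mixed hard Lefschetz theorem and the mixed Hodge--Riemann relations for all real ample classes.
\item If $\conjB(X)$ or $\conjD(X)$ holds, then every real ample class $\omega$ is Lefschetz on $N^\bullet(X)_\RR$, and the signature of each $Q^i_\omega$ is independent of $\omega$.
\end{enumerate}
\end{headthm}

Theorem~\ref{headC} does not produce a first polarization for which the conjectures hold, but it gives unconditional results whenever one is known.
Ito \cite{Ito05} proved the Hodge standard conjecture for the blow-up of projective space along all its linear subspaces over a finite field, with respect to the polarizations invariant under the projective linear group.
Adiprasito, Huh, and Katz \cite{AHK18} proved it for the wonderful variety of any hyperplane arrangement, with respect to a cone of ample classes defined in terms of the matroid.
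We remove the restriction on the polarization.

\begin{headcor}[Corollary~\ref{cor_wonderful}]\label{headD}
The wonderful variety of an essential hyperplane arrangement over any algebraically closed field satisfies the Hodge standard conjecture with respect to every ample class.
\end{headcor}

All of these results come from one formula (Proposition~\ref{prop_formula}): the product $D_0\cdots D_k$ is the volume polynomial of an exterior power of $H$ whose lowest graded piece is a line.
Taking such exterior powers is a familiar device for variations of Hodge structure, and the local log-concavity in Lemma~\ref{lem_local} is a linear algebra form of Griffiths' positivity of the determinants of Hodge bundles \cite{Gri70}.
For Theorem~\ref{headC}, the point is that the formula replaces a determinant by a multilinear function, and a rational linear function cannot change sign without having a rational zero.
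Such zeros are excluded by the hard Lefschetz theorem for complete intersections in the powers of $X$.

\medskip
\noindent\textbf{Outline.}
Section~\ref{sec_prelim} contains the definitions and the results that we quote.
The formula for $D_0\cdots D_k$ is established in Section~\ref{sec_exterior}.
Theorems~\ref{headA} and~\ref{headB} are deduced from it in Section~\ref{sec_convex}, and Theorem~\ref{headC} and Corollary~\ref{headD} in Section~\ref{sec_polarization}.

\section{Preliminaries}\label{sec_prelim}

Here we fix our conventions and state the known results on which the proofs rely.
Throughout, $V$ is a finite-dimensional real vector space, and a \emph{cone} is a subset stable under multiplication by positive scalars.

\subsection{Poincar\'e modules}

\begin{definition}
A \emph{Poincar\'e module of degree $n$} is a finite-dimensional graded real vector space $H=\bigoplus_{i=0}^nH^i$ together with the following data:
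\begin{enumerate}[\rm (i)]
\item a nondegenerate symmetric bilinear form $\langle\,,\rangle$ with $\langle H^i,H^j\rangle=0$ for $i+j\ne n$;
\item a linear map $V\to\operatorname{End}(H)$ whose image consists of commuting self-adjoint operators of degree one.
\end{enumerate}
\end{definition}

We allow $H^0=0$, and we write $h_i=\dim H^i$.
For $\omega\in V$ and $i\le n/2$, set
\[
Q^i_\omega(x,y)=\langle\omega^{n-2i}x,y\rangle\quad(x,y\in H^i),
\qquad
P^i_\omega=\ker\big(\omega^{n-2i+1}\colon H^i\to H^{n-i+1}\big).
\]
Let $D_i(\omega)$ be the determinant of $Q^i_\omega$ in a fixed basis of $H^i$, the empty determinant being $1$.
So $\omega$ is Lefschetz if no $D_i(\omega)$ vanishes, and it is Hodge--Riemann if moreover each $(-1)^iQ^i_\omega$ is positive definite on $P^i_\omega$.

\begin{remark}\label{rem_strings}
Let $\omega$ be Lefschetz.
Then $H$ has the Lefschetz decomposition
\[
H=\bigoplus_{j\le n/2}\ \bigoplus_{a=0}^{n-2j}\omega^aP^j_\omega,
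\]
in which summands with different $j$ are orthogonal.
In particular, $\dim P^j_\omega=h_j-h_{j-1}$ and $Q^j_\omega$ is nondegenerate on $P^j_\omega$.
Choose a $Q^j_\omega$-orthogonal basis of each $P^j_\omega$.
Every basis vector $p\in P^j_\omega$ generates a \emph{string}, with basis $p,\omega p,\ldots,\omega^{n-2j}p$, and $H$ is the orthogonal direct sum of the strings.
The pairing $\langle\omega^ap,\omega^bp\rangle$ equals $q_p:=Q^j_\omega(p,p)$ if $a+b=n-2j$, and is zero otherwise.
\end{remark}

\begin{remark}\label{rem_clopen}
The Hodge--Riemann locus is a union of connected components of the open set of Lefschetz classes.
\end{remark}
\begin{proof}
Over this open set the kernels $P^i_\omega$ have constant dimension, so they form a vector bundle.
The forms $Q^i_\omega$ are nondegenerate on its fibers, and hence their signatures on the fibers are locally constant.
\end{proof}

\subsection{Mixed relations and Lorentzian polynomials}

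The following is the case of Cattani's theorem in which all Hodge types are of the form $(i,i)$.
It rests on the descent lemma of \cite{CKS87,KK87}.

\begin{theorem}[\cite{Cat08}]\label{thm_cattani}
Let $H$ be a Poincar\'e module of degree $n$, and let $\cC\subset V$ be an open convex cone consisting of Hodge--Riemann classes.
Let $i\le n/2$ and $\omega_0,\omega_1,\ldots,\omega_{n-2i}\in\cC$, and put $\Omega=\omega_1\cdots\omega_{n-2i}$.
Then:
\begin{enumerate}[\rm (i)]
\item $\Omega\colon H^i\to H^{n-i}$ is bijective.
\item $(-1)^i\langle\Omega x,x\rangle>0$ for every nonzero $x\in H^i$ with $\omega_0\Omega x=0$.
\end{enumerate}
\end{theorem}

We refer to (i) and (ii) as the \emph{mixed hard Lefschetz theorem} and the \emph{mixed Hodge--Riemann relations} on $\cC$.

\begin{definition}[\cite{BL23}]
A homogeneous polynomial $F$ of degree $d$ on $V$ is \emph{Lorentzian on} an open convex cone $\cC$ if the following conditions hold for all $v_1,\ldots,v_d\in\cC$:
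\begin{enumerate}[\rm (i)]
\item $\partial_{v_1}\cdots\partial_{v_d}F>0$.
\item If $d\ge2$, the bilinear form $(x,y)\mapsto\partial_x\partial_y\partial_{v_3}\cdots\partial_{v_d}F$ on $V$ has exactly one positive eigenvalue.
\end{enumerate}
\end{definition}

When $\cC$ is the positive orthant, these are the nonzero Lorentzian polynomials of \cite{BH20}.

\subsection{The standard conjectures}\label{subsec_standard}

Let $X$ be a smooth connected projective variety of dimension $n$ over an algebraically closed field.
We write $\HH^\bullet(X)$ for its $\ell$-adic cohomology, where $\ell$ is a prime different from the characteristic, and we trivialize the Tate twists.
Let $A^i(X)\subset\HH^{2i}(X)$ be the $\QQ$-span of the classes of cycles of codimension $i$, and let $N^i(X)$ be its quotient by numerical equivalence.
The spaces $N^i(X)$ are finite-dimensional, and $N^\bullet(X)_\RR$ is a Poincar\'e module of degree $n$ for $V=N^1(X)_\RR$.
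The real ample classes form an open convex cone in $V$, whose rational points are the classes of ample $\QQ$-divisors.
For an ample class $L$, we consider the following statements.
\begin{itemize}
\item $\conjA(X,L)$: the map $L^{n-2i}\colon A^i(X)\to A^{n-i}(X)$ is bijective for all $i\le n/2$.
\item $\Hdg(X,L)$: for all $i\le n/2$, we have $(-1)^i\int_XL^{n-2i}x^2>0$ for every nonzero $x\in A^i(X)$ with $L^{n-2i+1}x=0$.
\item $\conjB(X)$: for all $j\le n$, the inverse of $L^{n-j}\colon\HH^j(X)\to\HH^{2n-j}(X)$ is induced by an algebraic correspondence with rational coefficients.
\item $\conjD(X)$: the map $A^\bullet(X)\to N^\bullet(X)$ is bijective.
\end{itemize}

\begin{theorem}[{\cite[\S 2]{Kle68}, \cite[\S 4]{Kle94}}]\label{thm_kleiman}
The statement $\conjB(X)$ is independent of $L$ and is stable under products of varieties.
It implies $\conjA(X,L)$ for every $L$, and it implies that the K\"unneth projectors of $X$ are algebraic.
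\end{theorem}

The next observation is also classical (see \cite[\S 5]{Kle94}).

\begin{remark}\label{rem_AD}
Together, $\conjA(X,L)$ and $\Hdg(X,L)$ imply $\conjD(X)$.
\end{remark}
\begin{proof}
Let $i\le n/2$.
By $\conjA(X,L)$, every $x\in A^i(X)$ can be written as $\sum_{j\le i}L^{i-j}p_j$ with $p_j\in A^j(X)$ and $L^{n-2j+1}p_j=0$.
If $x\neq0$, some $p_j$ is nonzero, and then
\[
\int_XL^{n-2i}x\cdot L^{i-j}p_j=\int_XL^{n-2j}p_j^2\ne0.
\]
So neither $x$ nor $L^{n-2i}x$ is numerically trivial.
Every element of $A^{n-i}(X)$ has the form $L^{n-2i}x$, and the claim follows.
\end{proof}

\section{Lefschetz determinants and exterior powers}\label{sec_exterior}

In this section, we express $D_0\cdots D_k$ as the volume polynomial of an auxiliary module.

Let $H$ be a Poincar\'e module of degree $n$.
The tensor power $H^{\otimes m}$ is a Poincar\'e module of degree $mn$, with the product pairing and with $\omega\in V$ acting as $\sum_{a=1}^m1\otimes\cdots\otimes\omega\otimes\cdots\otimes1$.
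Similarly, the ordinary exterior power $\bigwedge^mH$ (formed without Koszul signs) is a Poincar\'e module of degree $mn$, with $\omega$ acting as a derivation and with
\[
\langle x_1\wedge\cdots\wedge x_m,\;y_1\wedge\cdots\wedge y_m\rangle=\det\big(\langle x_a,y_b\rangle\big)_{a,b}.
\]
The map $x_1\wedge\cdots\wedge x_m\mapsto\sum_\sigma\operatorname{sgn}(\sigma)\,x_{\sigma(1)}\otimes\cdots\otimes x_{\sigma(m)}$ embeds $\bigwedge^mH$ in $H^{\otimes m}$.
It respects the grading and the action of $V$, and it multiplies the pairing by $m!$.

The following lemma is standard (cf.~\cite[\S 7]{AHK18}).

\begin{lemma}\label{lem_tensor}
If $\omega$ is Hodge--Riemann for $H$, then it is Hodge--Riemann for $H^{\otimes m}$ and for $\bigwedge^mH$.
\end{lemma}
\begin{proof}
Decompose $H$ into strings as in Remark~\ref{rem_strings}, and rescale so that $q_p=(-1)^j$ for $p\in P^j_\omega$.
Then $H^{\otimes m}$ is the orthogonal direct sum of the tensor products of $m$ strings.
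Consider such a product, with generators in degrees $j_1,\ldots,j_m$, and put $J=j_1+\cdots+j_m$.
It is the even cohomology of
\[
Z=\PP_\CC^{\,n-2j_1}\times\cdots\times\PP_\CC^{\,n-2j_m},
\]
with $\HH^{2(i-J)}(Z,\RR)$ placed in degree $i$, the pairing multiplied by $(-1)^J$, and $\omega$ acting as the sum of the hyperplane classes.
Since $mn-2i=\dim Z-2(i-J)$, the claim for $H^{\otimes m}$ follows from the hard Lefschetz theorem and the Hodge--Riemann relations on $Z$.

The injectivity of $\omega^{mn-2i}$ in degree $i$ and the positivity on the kernel of $\omega^{mn-2i+1}$ pass to the submodule $\bigwedge^mH$.
Its pieces of degrees $i$ and $mn-i$ have the same dimension, so injectivity gives bijectivity.
\end{proof}

\begin{setup}\label{setup_wedge}
Fix $k\le n/2$ and put
\[
m=\sum_{i=0}^kh_i,\qquad s=\sum_{i=0}^ki\,h_i,\qquad d=mn-2s=\sum_{i=0}^k(n-2i)h_i,\qquad M=\textstyle\bigwedge^mH.
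\]
Let $e_1,\ldots,e_m$ be the union of the chosen bases of $H^0,\ldots,H^k$, and let $e=e_1\wedge\cdots\wedge e_m$.
Any other set of $m$ vectors from a homogeneous basis of $H$ extending $e_1,\ldots,e_m$ has total degree greater than $s$.
Therefore
\begin{equation}\label{eq_line}
M^i=0\ \text{ for } i<s,\qquad M^s=\RR e.
\end{equation}
By duality, $M^i=0$ for $i>s+d$, and $\langle\,\cdot\,,e\rangle\colon M^{s+d}\to\RR$ is an isomorphism.
We define a symmetric multilinear form and a polynomial on $V$ by
\[
\Phi_k(v_1,\ldots,v_d)=(-1)^s\langle v_1\cdots v_d\,e,\,e\rangle,
\qquad
F_k(\omega)=\frac1{d!}\,\Phi_k(\omega,\ldots,\omega).
\]
\end{setup}

The main result of this section is the following formula.

\begin{proposition}\label{prop_formula}
Assume Setup~\ref{setup_wedge} and that $H$ has a Lefschetz class.
Then there is a nonzero constant $c$ such that
\[
F_k=c\,D_0D_1\cdots D_k
\]
as polynomials on $V$.
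\end{proposition}
\begin{proof}
Since $\omega$ acts on $M$ as a derivation, $\exp(\omega)$ acts on $M$ as the $m$-th exterior power of its action on $H$.
Only the term of order $d$ of the exponential contributes to $\langle\exp(\omega)e,e\rangle$, and so
\begin{equation}\label{eq_gram}
(-1)^sF_k(\omega)=\langle\exp(\omega)e,e\rangle=\det\big(\langle\exp(\omega)e_a,e_b\rangle\big)_{1\le a,b\le m}.
\end{equation}

The Lefschetz classes are dense in $V$, so it suffices to show that the ratio of \eqref{eq_gram} to $D_0(\omega)\cdots D_k(\omega)$ is the same nonzero number for all of them.
Fix a Lefschetz class $\omega$.
A change of the bases of $H^0,\ldots,H^k$ multiplies both quantities by the square of its determinant.
Hence we may compute the ratio in the basis formed by the vectors $\omega^ap$, where $p\in P^j_\omega$ is as in Remark~\ref{rem_strings}, $j\le k$, and $0\le a\le k-j$.

In this basis $Q^i_\omega$ is diagonal, with one entry $q_p$ for each $p$ of degree at most $i$.
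Thus
\[
D_0(\omega)\cdots D_k(\omega)=\prod_{j=0}^k\ \prod_{\deg p=j}q_p^{\,k-j+1}.
\]
The matrix in \eqref{eq_gram} is block diagonal with one block for each $p$.
If $p$ has degree $j$, its block has determinant $q_p^{\,k-j+1}\,\gamma(n-2j,k-j)$, where
\[
\gamma(r,u)=\det\Big(\frac1{(r-a-b)!}\Big)_{0\le a,b\le u}\qquad(r\ge2u).
\]
The ratio is therefore $\prod_{j=0}^k\gamma(n-2j,k-j)^{h_j-h_{j-1}}$, which does not depend on $\omega$.

It remains to see that $\gamma(r,u)\ne0$.
After row $a$ is multiplied by $(r-a)!$, the entry in column $b$ becomes the value at $t=r-a$ of the monic polynomial $t(t-1)\cdots(t-b+1)$ of degree $b$.
The resulting determinant is the Vandermonde determinant of the distinct numbers $r,r-1,\ldots,r-u$.
\end{proof}

\section{Convexity of the Hodge--Riemann locus}\label{sec_convex}

In this section, we prove Theorems~\ref{headA} and~\ref{headB}.
We start with an inequality that uses a single Hodge--Riemann class.

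\begin{lemma}\label{lem_local}
Assume Setup~\ref{setup_wedge}, and let $\omega$ be Hodge--Riemann for $H$.
Then $F_k(\omega)>0$ and $\partial_v^2\log F_k(\omega)\le0$ for every $v\in V$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem_tensor}, $\omega$ is Hodge--Riemann for $M$.
We have $\omega^{d+1}e=0$, so the relation in degree $s$ gives $F_k(\omega)>0$.
The second claim is clear if $d\le1$.
For $d\ge2$, consider the form $\beta(x,y)=(-1)^s\langle\omega^{d-2}x,y\rangle$ on $M^{s+1}$.
At the point $\omega$ we have
\[
\beta(\omega e,\omega e)=d!\,F_k,\qquad
\beta(\omega e,ve)=(d-1)!\,\partial_vF_k,\qquad
\beta(ve,ve)=(d-2)!\,\partial_v^2F_k.
\]
Write $ve=t\,\omega e+p$ with $t\in\RR$ and $\beta(p,\omega e)=0$.
Then $\langle\omega^{d-1}p,e\rangle=0$, which means that $\omega^{d-1}p=0$.
The Hodge--Riemann relation for $M$ in degree $s+1$ now yields $\beta(p,p)\le0$.
It follows that
\[
\beta(\omega e,\omega e)\,\beta(ve,ve)\le t^2\beta(\omega e,\omega e)^2=\beta(\omega e,ve)^2.
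\]
Equivalently, $F_k\,\partial_v^2F_k\le\frac{d-1}d(\partial_vF_k)^2$ at $\omega$, and this implies the claim.
\end{proof}

\begin{theorem}\label{thm_convex}
Let $H$ be a Poincar\'e module and $\cK$ be a connected component of its Hodge--Riemann locus.
Then $\cK$ is an open convex cone, on which the mixed hard Lefschetz theorem and the mixed Hodge--Riemann relations hold.
\end{theorem}
\begin{proof}
Let $F=F_k$ with $k=\lfloor n/2\rfloor$.
By Proposition~\ref{prop_formula}, the set of Lefschetz classes is $\{F\ne0\}$.
By Remark~\ref{rem_clopen}, $\cK$ is a connected component of this set.
In particular, $\cK$ is open, and it is a cone because $F$ is homogeneous.

Fix $\omega_0\in\cK$, and let $S$ be the set of $\omega\in\cK$ such that the segment $[\omega_0,\omega]$ lies in $\cK$.
The set $S$ contains $\omega_0$, and it is open because segments are compact.
For $\omega\in S$, Lemma~\ref{lem_local} shows that $\log F$ is concave on $[\omega_0,\omega]$.
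Hence
\[
F\big((1-t)\omega_0+t\omega\big)\ge\min\{F(\omega_0),F(\omega)\}\qquad\text{for }0\le t\le1.
\]
By continuity, this inequality also holds for any $\omega\in\cK$ in the closure of $S$, and its right-hand side is then positive.
For such $\omega$, the segment $[\omega_0,\omega]$ is a connected subset of $\{F\neq0\}$ that meets $\cK$, so it lies in $\cK$.
Thus $S$ is closed in $\cK$, and $S=\cK$.
This proves that $\cK$ is convex.
The last assertion follows from Theorem~\ref{thm_cattani}.
\end{proof}

Once convexity is known, Lemma~\ref{lem_local} can be strengthened as follows.

\begin{theorem}\label{thm_lorentzian}
Let $\cK$ be as in Theorem~\ref{thm_convex} and $k\le n/2$.
Then one of the polynomials $\pm D_0\cdots D_k$ is Lorentzian on $\cK$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop_formula}, it is enough to treat $F_k$.
By Theorem~\ref{thm_convex} and Lemma~\ref{lem_tensor}, we may apply Theorem~\ref{thm_cattani} to the module $M$ and the cone $\cK$.
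Let $v_1,\ldots,v_d\in\cK$.
Since $M^{s+d+1}=0$, the mixed relation in degree $s$ gives
\[
\partial_{v_1}\cdots\partial_{v_d}F_k=\Phi_k(v_1,\ldots,v_d)>0.
\]
Suppose that $d\ge2$.
By the mixed relation in degree $s+1$, the form $(-1)^s\langle v_3\cdots v_d\,x,y\rangle$ on $M^{s+1}$ is negative definite on the kernel of $v_2\cdots v_d\colon M^{s+1}\to M^{s+d}$.
The target is a line, so this form has at most one positive eigenvalue.
The same is then true of its pullback along $v\mapsto ve$, which is
\[
(x,y)\longmapsto\Phi_k(x,y,v_3,\ldots,v_d)=\partial_x\partial_y\partial_{v_3}\cdots\partial_{v_d}F_k.
\]
The pullback is positive at $(v_2,v_2)$, so it has exactly one positive eigenvalue.
\end{proof}

The next two examples show that one has to pass to a component in Theorem~\ref{thm_convex}, and to a product in Theorem~\ref{thm_lorentzian}.

\begin{example}[Blow-ups of $\PP^3$]\label{ex_blowup}
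Let $H$ be the even cohomology of the blow-up of $\PP^3_\CC$ at $r$ distinct points.
Write $\omega=c_0E_0+\cdots+c_rE_r$, where $E_0$ is the hyperplane class and $E_1,\ldots,E_r$ are the exceptional divisors.
Then $D_0=c_0^3+\cdots+c_r^3$ and $Q^1_\omega=\operatorname{diag}(c_0,\ldots,c_r)$.
The class $\omega$ is Hodge--Riemann exactly when $D_0>0$, one $c_j$ is positive, and the others are negative.
So there are $r+1$ components.
Writing $b_j=-c_j$, the component containing the ample cone is
\[
\cK=\big\{b_1,\ldots,b_r>0,\ \ c_0>(b_1^3+\cdots+b_r^3)^{1/3}\big\}.
\]
For $r\ge2$ it contains classes with $b_1+b_2>c_0$, and these are not nef.
\end{example}

\begin{example}[A divisor of bidegree $(1,1)$]\label{ex_flag}
Let $H$ be the even cohomology of a smooth divisor of bidegree $(1,1)$ in $\PP^2_\CC\times\PP^2_\CC$, and let $x,y$ be the coordinates of $\omega$ in the basis of hyperplane classes.
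Then $D_0=3xy(x+y)$ and $D_1=-(x^2+xy+y^2)$.
The function $|D_1|$ is not log-concave on the ample cone $\{x,y>0\}$.
On the other hand,
\[
-\tfrac13D_0D_1=x^4y+2x^3y^2+2x^2y^3+xy^4=\tfrac15\sum_{j=1}^4\binom5jx^jy^{5-j}
\]
is Lorentzian, with equality in the two middle ultra log-concavity inequalities.
\end{example}

\section{Independence of the polarization}\label{sec_polarization}

In this section, we show that the ample cone of a variety cannot cross the boundary of the Hodge--Riemann locus.
We first give a criterion for abstract modules, and then verify it for algebraic cycles.

\subsection{From rational classes to real classes}

\begin{setup}\label{setup_rational}
Let $H=H_\QQ\otimes\RR$ be a Poincar\'e module of degree $n$ for $V=V_\QQ\otimes\RR$, whose grading, pairing, and action are defined over $\QQ$.
Let $\cC\subset V$ be a nonempty open convex cone, and put $\cC_\QQ=\cC\cap V_\QQ$.
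We consider the following condition:
\begin{enumerate}
\item[$(*)$] For all $m\ge1$, $i\le mn/2$, and $\omega_1,\ldots,\omega_{mn-2i}\in\cC_\QQ$, the operator $\omega_1\cdots\omega_{mn-2i}$ is injective on the piece of degree $i$ of $H_\QQ^{\otimes m}$.
\end{enumerate}
\end{setup}

\begin{proposition}\label{prop_criterion}
Assume Setup~\ref{setup_rational} and condition $(*)$.
Then every $\omega\in\cC$ is Lefschetz, and the signature of each $Q^i_\omega$ is constant on $\cC$.
If one class in $\cC$ is Hodge--Riemann, then all of them are.
\end{proposition}
\begin{proof}
We may assume that $H\neq0$.
By $(*)$ with $m=1$, the classes in $\cC_\QQ$ are Lefschetz, so Proposition~\ref{prop_formula} applies.
We use Setup~\ref{setup_wedge} with $k=\lfloor n/2\rfloor$ and with rational bases, and we write $\Phi=\Phi_k$.
This form takes rational values on $V_\QQ^{\,d}$.

Let $v_1,\ldots,v_d\in\cC_\QQ$.
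Since $M$ is a submodule of $H^{\otimes m}$ and $d=mn-2s$, condition $(*)$ shows that $v_1\cdots v_d\,e$ is a nonzero element of $M^{s+d}$.
Pairing with $e$ is injective on this space, and therefore
\begin{equation}\label{eq_nonzero}
\Phi(v_1,\ldots,v_d)\ne0\qquad\text{for all }v_1,\ldots,v_d\in\cC_\QQ.
\end{equation}

We claim that $\Phi$ has constant sign on $\cC_\QQ^{\,d}$.
Two tuples can be joined by changing one entry at a time, so by symmetry it suffices to exclude that
\[
a=\Phi(v,v_2,\ldots,v_d)>0\qquad\text{and}\qquad b=-\Phi(v',v_2,\ldots,v_d)>0
\]
for some $v,v',v_2,\ldots,v_d\in\cC_\QQ$.
The numbers $a$ and $b$ would be rational, so $bv+av'$ would lie in $\cC_\QQ$.
But $\Phi(bv+av',v_2,\ldots,v_d)=0$, contradicting \eqref{eq_nonzero}.

Now let $\omega\in\cC$.
As $\cC$ is open, $\omega$ is a convex combination of finitely many points of $\cC_\QQ$.
Expanding $\Phi(\omega,\ldots,\omega)$ by multilinearity, we obtain a convex combination of nonzero numbers of the same sign.
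Hence $F_k(\omega)\ne0$, and $\omega$ is Lefschetz by Proposition~\ref{prop_formula}.
The remaining assertions follow from the connectedness of $\cC$ and Remark~\ref{rem_clopen}.
\end{proof}

The tensor powers in $(*)$ cannot be omitted.

\begin{example}\label{ex_wall}
Let $n=1$ and $H^0=H^1=\RR^2$, paired by the dot product.
Let $(x,y)\in V=\RR^2$ act by the matrix $\left(\begin{smallmatrix}x&y\\y&2x\end{smallmatrix}\right)$, and let $\cC=\{x>0\}$.
The determinant $D_0=2x^2-y^2$ has no zero in $\cC_\QQ$, so $(*)$ holds for $m=1$.
Nevertheless, $(1,0)$ is Hodge--Riemann and $(1,2)$ is not.
The irrational wall between them is detected by rational classes on $\bigwedge^2H$: the form $\Phi_0((x,y),(x',y'))=4xx'-2yy'$ vanishes on the pair $(1,1)$, $(1,2)$.
\end{example}

\subsection{Algebraic cycles}

We return to the notation of \S\ref{subsec_standard}.
For rational ample classes, the mixed hard Lefschetz theorem is a well-known consequence of the weak and hard Lefschetz theorems.
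We recall the argument.

\begin{lemma}\label{lem_mixed}
Let $Y$ be a smooth connected projective variety of dimension $N$, and let $L_1,\ldots,L_r$ be ample $\QQ$-divisors on $Y$, with $r\le N$.
\begin{enumerate}[\rm (i)]
\item The map $u=L_1\cdots L_r\colon\HH^{N-r}(Y)\to\HH^{N+r}(Y)$ is bijective.
\item If $\conjB(Y)$ holds and $N-r=2i$, then $L_1\cdots L_r$ is injective on $N^i(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The case $r=0$ is trivial, and the case $r=1$ is part of \cite[Th\'eor\`eme 4.1.1]{Del80}.
Let $r\ge2$.
After rescaling $L_r$, Bertini's theorem gives a smooth connected very ample divisor $\iota\colon Z\hookrightarrow Y$ of class $L_r$.
By the projection formula, $u$ is the composition
\[
\HH^{N-r}(Y)\xrightarrow{\ \iota^*\ }\HH^{N-r}(Z)\xrightarrow{\ L_1\cdots L_{r-1}\ }\HH^{N+r-2}(Z)\xrightarrow{\ \iota_*\ }\HH^{N+r}(Y).
\]
As $N-r<\dim Z$, the first map is bijective by the weak Lefschetz theorem.
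The last map is its Poincar\'e dual, and the middle one is bijective by induction on $r$.

(ii) By $\conjB(Y)$, there is an isomorphism $\theta\colon\HH^{N+r}(Y)\to\HH^{N-r}(Y)$ induced by an algebraic correspondence.
Then $g=\theta u$ is an automorphism of $\HH^{N-r}(Y)$ induced by an algebraic correspondence.
The K\"unneth projectors of $Y$ are algebraic by Theorem~\ref{thm_kleiman}, so the trace formula expresses the traces of the powers of $g$ as intersection numbers.
Hence the characteristic polynomial of $g$ has rational coefficients, and $g^{-1}\in\QQ[g]$ by the Cayley--Hamilton theorem.
It follows that $u^{-1}=g^{-1}\theta$ is induced by an algebraic correspondence.
Such correspondences preserve numerical triviality.
So if $x\in A^i(Y)$ and $u(x)$ is numerically trivial, then so is $x$.
\end{proof}

\begin{theorem}\label{thm_real_HL}
Let $X$ be a smooth connected projective variety that satisfies $\conjB(X)$ or $\conjD(X)$.
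Then every real ample class $\omega$ is Lefschetz for $N^\bullet(X)_\RR$, and the signature of each $Q^i_\omega$ is independent of $\omega$.
If one real ample class is Hodge--Riemann for $N^\bullet(X)_\RR$, then all of them are.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop_criterion}, we only have to verify $(*)$ for $H_\QQ=N^\bullet(X)$ and the ample cone.
Let $Y=X^m$, with projections $\pi_1,\ldots,\pi_m$, and consider the graded map
\[
\kappa\colon N^\bullet(X)^{\otimes m}\longrightarrow N^\bullet(Y),\qquad x_1\otimes\cdots\otimes x_m\longmapsto\pi_1^*x_1\cdots\pi_m^*x_m.
\]
It preserves the pairings.
The pairing on the source is nondegenerate, so $\kappa$ is injective.
For an ample $\QQ$-divisor $L$ on $X$, the map $\kappa$ carries the action of $L$ to multiplication by $L^{[m]}=\pi_1^*L+\cdots+\pi_m^*L$, which is ample on $Y$.
Let $L_1,\ldots,L_{mn-2i}$ be ample $\QQ$-divisors on $X$, and put $u=L_1^{[m]}\cdots L_{mn-2i}^{[m]}$.

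Suppose that $\conjB(X)$ holds.
Then $\conjB(Y)$ holds by Theorem~\ref{thm_kleiman}, so $u$ is injective on $N^i(Y)$ by Lemma~\ref{lem_mixed}(ii).
This gives $(*)$.

Suppose instead that $\conjD(X)$ holds.
Then $N^\bullet(X)=A^\bullet(X)$, and the same formula defines a lift $\widetilde\kappa\colon N^\bullet(X)^{\otimes m}\to A^\bullet(Y)$ of $\kappa$.
The lift is injective because $\kappa$ is, and it also carries the action of $L$ to multiplication by $L^{[m]}$.
By Lemma~\ref{lem_mixed}(i), $u$ is injective on $A^i(Y)\subset\HH^{2i}(Y)$, and again we obtain $(*)$.
\end{proof}

Note that the second case of the proof assumes no conjecture for the powers of $X$.
We can now prove the main result of this section.

\begin{theorem}\label{thm_independent}
Let $X$ be a smooth connected projective variety.
Suppose that $\conjA(X,L_0)$ and $\Hdg(X,L_0)$ hold for one ample class $L_0$.
Then $\conjA(X,L)$ and $\Hdg(X,L)$ hold for every ample class $L$, and $A^\bullet(X)_\RR$ satisfies the mixed hard Lefschetz theorem and the mixed Hodge--Riemann relations on the real ample cone.
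\end{theorem}
\begin{proof}
By Remark~\ref{rem_AD}, we have $A^\bullet(X)=N^\bullet(X)$.
A positive definite quadratic form on a finite-dimensional $\QQ$-vector space stays positive definite over $\RR$, as one sees by diagonalizing it.
Therefore $L_0$ is Hodge--Riemann for $A^\bullet(X)_\RR$.
By Theorem~\ref{thm_real_HL}, so is every real ample class.
For a rational ample class $L$ this gives $\conjA(X,L)$ and $\Hdg(X,L)$, and the mixed statements follow from Theorem~\ref{thm_cattani}.
\end{proof}

\begin{corollary}\label{cor_B}
If $\conjB(X)$ or $\conjD(X)$ holds, then the validity of $\Hdg(X,L)$ does not depend on $L$.
\end{corollary}
\begin{proof}
Either hypothesis implies $\conjA(X,L)$ for all $L$, by Theorem~\ref{thm_kleiman} and Theorem~\ref{thm_real_HL} respectively.
Now apply Theorem~\ref{thm_independent}.
\end{proof}

Finally, let $\cA$ be a finite set of hyperplanes in $\PP^n$ that is \emph{essential}, meaning that their common intersection is empty.
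The \emph{wonderful variety} $X_\cA$ of De Concini and Procesi \cite{DCP95} is obtained by blowing up the points that are intersections of members of $\cA$, then the strict transforms of the lines that are such intersections, and so on.
It is a smooth closed subvariety of the permutohedral toric variety on the set $\cA$.

\begin{corollary}\label{cor_wonderful}
Over any algebraically closed field, $\conjA(X_\cA,L)$ and $\Hdg(X_\cA,L)$ hold for every ample class $L$, and their mixed versions hold on the real ample cone of $X_\cA$.
\end{corollary}
\begin{proof}
The Chow ring of $X_\cA$ is the Chow ring of the matroid of $\cA$ (see \cite{DCP95,FY04} and \cite[\S 5]{AHK18}).
This ring satisfies Poincar\'e duality \cite[\S 6]{AHK18}, so with rational coefficients it coincides with both $A^\bullet(X_\cA)$ and $N^\bullet(X_\cA)$.
By \cite[Theorem 1.4]{AHK18}, the class associated to any strictly submodular function on the subsets of $\cA$ is Hodge--Riemann.
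For a rational such function, this class is the restriction of an ample class on the permutohedral variety, and hence it is ample on $X_\cA$.
Theorem~\ref{thm_independent} gives the result.
\end{proof}

Our argument needs one of the statements $\conjA(X,L_0)$, $\conjB(X)$, or $\conjD(X)$ in order to pass from cohomology to intersection numbers.
We do not know whether this can be avoided.

\begin{question}
Suppose only that one ample class is Hodge--Riemann for $N^\bullet(X)_\RR$, with no assumption on homological equivalence.
Is every ample class then Hodge--Riemann for $N^\bullet(X)_\RR$?
\end{question}

\begin{thebibliography}{McM93}

\bibitem[AHK18]{AHK18}
K.~Adiprasito, J.~Huh, and E.~Katz, \emph{Hodge theory for combinatorial geometries}, Ann. of Math. (2) \textbf{188} (2018), 381--452.

\bibitem[AHL25]{AHL25}
O.~Amini, J.~Huh, and M.~Larson, \emph{A decomposition theorem for Lefschetz modules}, preprint, 2025.

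\bibitem[Anc21]{Anc21}
G.~Ancona, \emph{Standard conjectures for abelian fourfolds}, Invent. Math. \textbf{223} (2021), 149--212.

\bibitem[BH20]{BH20}
P.~Br\"and\'en and J.~Huh, \emph{Lorentzian polynomials}, Ann. of Math. (2) \textbf{192} (2020), 821--891.

\bibitem[BL23]{BL23}
P.~Br\"and\'en and J.~Leake, \emph{Lorentzian polynomials on cones}, preprint, 2023, arXiv:2304.13203.

\bibitem[Cat08]{Cat08}
E.~Cattani, \emph{Mixed Lefschetz theorems and Hodge--Riemann bilinear relations}, Int. Math. Res. Not. IMRN (2008), Art. ID rnn025.

\bibitem[CKS87]{CKS87}
E.~Cattani, A.~Kaplan, and W.~Schmid, \emph{$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. \textbf{87} (1987), 217--252.

\bibitem[CNS16]{CNS16}
V.~Cort\'es, M.~Nardmann, and S.~Suhr, \emph{Completeness of hyperbolic centroaffine hypersurfaces}, Comm. Anal. Geom. \textbf{24} (2016), 59--92.

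\bibitem[DCP95]{DCP95}
C.~De Concini and C.~Procesi, \emph{Wonderful models of subspace arrangements}, Selecta Math. (N.S.) \textbf{1} (1995), 459--494.

\bibitem[Del80]{Del80}
P.~Deligne, \emph{La conjecture de Weil. II}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{52} (1980), 137--252.

\bibitem[EW14]{EW14}
B.~Elias and G.~Williamson, \emph{The Hodge theory of Soergel bimodules}, Ann. of Math. (2) \textbf{180} (2014), 1089--1136.

\bibitem[FY04]{FY04}
E.~M.~Feichtner and S.~Yuzvinsky, \emph{Chow rings of toric varieties defined by atomic lattices}, Invent. Math. \textbf{155} (2004), 515--536.

\bibitem[Gar59]{Gar59}
L.~G\aa rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. \textbf{8} (1959), 957--965.

\bibitem[Gri70]{Gri70}
P.~A.~Griffiths, \emph{Periods of integrals on algebraic manifolds. III}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{38} (1970), 125--180.

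\bibitem[Gro69]{Gro69}
A.~Grothendieck, \emph{Standard conjectures on algebraic cycles}, Algebraic Geometry (Bombay, 1968), Oxford Univ. Press, London, 1969, pp.~193--199.

\bibitem[Ito05]{Ito05}
T.~Ito, \emph{Weight-monodromy conjecture for $p$-adically uniformized varieties}, Invent. Math. \textbf{159} (2005), 607--656.

\bibitem[KK87]{KK87}
M.~Kashiwara and T.~Kawai, \emph{The Poincar\'e lemma for variations of polarized Hodge structure}, Publ. Res. Inst. Math. Sci. \textbf{23} (1987), 345--407.

\bibitem[Kle68]{Kle68}
S.~L.~Kleiman, \emph{Algebraic cycles and the Weil conjectures}, Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, Amsterdam, 1968, pp.~359--386.

\bibitem[Kle94]{Kle94}
S.~L.~Kleiman, \emph{The standard conjectures}, Motives (Seattle, 1991), Proc. Sympos. Pure Math., vol.~55, Part 1, Amer. Math. Soc., Providence, RI, 1994, pp.~3--20.

\bibitem[LL97]{LL97}
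E.~Looijenga and V.~A.~Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. \textbf{129} (1997), 361--412.

\bibitem[McM93]{McM93}
P.~McMullen, \emph{On simple polytopes}, Invent. Math. \textbf{113} (1993), 419--444.

\bibitem[MW09]{MW09}
T.~Maeno and J.~Watanabe, \emph{Lefschetz elements of Artinian Gorenstein algebras and Hessians of homogeneous polynomials}, Illinois J. Math. \textbf{53} (2009), 591--603.

\bibitem[Wil22]{Wil22}
P.~M.~H.~Wilson, \emph{The topology of Calabi--Yau threefolds with Picard number three}, preprint, 2022.

\end{thebibliography}

\end{document}
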